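\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title{A sharp Zarankiewicz bound for points and spheres\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $m$ points in $\RR^d$, $d\ge2$, and $n$ regions, each bounded by a fixed number of spheres. We show that if their incidence graph is $K_{u,u}$-free, then up to a factor $O((mn)^\eps)$ it has at most
\[
(mn)^{\frac d{d+1}}+m^{\frac{d-1}d}n^{\frac{d^2+1}{d^2+d}}+m+n
\]
edges, and that these exponents are optimal for all $m$ and $n$. The same holds for every semi-algebraic graph in $(\RR^d,\RR^{d+1})$ whose defining polynomials are affine in the second point. This improves the bound of Fox, Pach, Sheffer, Suk, and Zahl for such graphs in every dimension. The proof combines polynomial partitioning, coarse dimension, and a transversality argument at two scales.
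\end{abstract}

\section{Introduction}

Let $P\subset\RR^{d_1}$ and $Q\subset\RR^{d_2}$, with $|P|=m$ and $|Q|=n$. A bipartite graph $G=(P,Q,E)$ is \emph{semi-algebraic of complexity at most $t$} if the adjacency of $p$ and $q$ is determined by the signs of $t$ polynomials $f_1(p,q),\ldots,f_t(p,q)$ of degree at most $t$. Fox, Pach, Sheffer, Suk, and Zahl \cite{FPSSZ} proved that if such a graph is $K_{u,u}$-free, then
\begin{equation}\label{eq:old}
|E(G)|=O\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}+\eps}n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big).
\end{equation}
The main question they left open is whether \eqref{eq:old} is tight.

The basic example with $d_1\ne d_2$ is given by points and spheres in $\RR^d$. A sphere has one parameter more than a hyperplane, and \eqref{eq:old} pays for that parameter. We determine its true effect in every dimension. In particular, it has no effect on the exponents when $m\ge n$.

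We say that $G$ has \emph{rank at most $k$} if each of its defining polynomials is a sum of $k$ products $\varphi(p)\psi(q)$ of polynomials of degree at most $t$. A graph in $(\RR^d,\RR^{d+1})$ whose polynomials are affine in $q$ has rank at most $d+2$. So does the incidence graph of points in $\RR^d$ and regions given by a fixed Boolean combination of balls. Put
\[
Z_d(m,n)=(mn)^{\frac d{d+1}}+m^{\frac{d-1}d}n^{\frac{d^2+1}{d^2+d}}+m+n .
\]

\begin{theorem}\label{th:main}
Let $d\ge2$, and let $G=(P,Q,E)$ be a semi-algebraic bipartite graph of complexity at most $t$ and rank at most $d+2$, with $P\subset\RR^d$, $|P|=m$, and $|Q|=n$. If $G$ is $K_{u,u}$-free, then for every $\eps>0$,
\[
|E(G)|\le C\,(mn)^\eps Z_d(m,n),
\]
where $C=C(d,t,u,\eps)$.
\end{theorem}

\begin{theorem}\label{th:lower}
For every $d\ge2$ and $\eps>0$ there are $u$ and $c>0$ with the following property. For all $m$ and $n$, there are $m$ points in $\RR^d$ and $n$ regions, each bounded by two spheres or hyperplanes, whose incidence graph is $K_{u,u}$-free and has at least $c\,(mn)^{-\eps}Z_d(m,n)$ edges.
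\end{theorem}

For $m=n$, the exponent in \eqref{eq:old} for $(\RR^d,\RR^{d+1})$ is $\frac{2d^2-1}{d^2+d-1}$, and the correct exponent for our class is $\frac{2d}{d+1}$. For $d=2,3,4$, the values $7/5$, $17/11$, $31/19$ become $4/3$, $3/2$, $8/5$.

We outline the proof. Inside a ball of radius $\rho$, spheres can be partitioned as efficiently as hyperplanes until an error of order $\rho^2$ becomes visible. For evenly spread configurations this already gives the theorem. An arbitrary configuration, however, might be so concentrated that the error is visible at once. We show that a minimal counterexample has a scale $\rho$ at which two kinds of transversality hold together: typical spheres through a point meet at large angles, and nearby spheres through it meet at angles somewhat larger than $\rho$. Counting intersections of both kinds limits the concentration. This count resembles Kaufman's proof of the projection theorem \cite{Kaufman}. The pigeonholing is organized by Hrushovski's coarse dimension \cite{Hru}, as in the work of Bays and Breuillard \cite{BB}.

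\medskip
\textbf{Previous work and lower bounds.} Tidor and Yu \cite{TY} removed the $\eps$ from \eqref{eq:old}. Smaller exponents are known in the plane, from cutting curves into pseudo-segments. For circles this method gives $m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n$ up to subpolynomial factors \cite{AS,ANPPSS,MT}. It was extended to algebraic curves by Sharir and Zahl \cite{SZ} and to semi-algebraic regions by Agarwal, Ezra, and Sharir \cite{AES}. A recent preprint \cite{Cut} lowers the number of cuts for circles and parabolas from about $n^{3/2}$ to about $n^{13/9}$. For non-degenerate spheres in $\RR^3$, Apfelbaum and Sharir \cite{ApS} obtained the term $m^{8/11}n^{9/11}$, which also appears in \eqref{eq:old}. For $d\ge3$ we know of no published improvement on the exponents of \eqref{eq:old} for spheres of arbitrary radii.

Our lower bound uses random points and thin random regions. This idea is due to Chazelle \cite{Chazelle}, who obtained the exponent $2d/(d+1)$ for off-line range searching. Afshani and Cheng \cite{AC} used thin annuli in a similar way.

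\medskip
\textbf{Applications.} Theorem \ref{th:main} bounds incidences between points and spheres in $\RR^d$. It also bounds incidences between points on an arbitrary hypersurface in $\RR^{d+1}$ and hyperplanes or simplices.

\medskip
\textbf{Organization.} Section \ref{sec:coarse} reduces Theorem \ref{th:main} to a statement about a single partitioning step. Section \ref{sec:geometry} describes the geometry of a counterexample to that statement, and Section \ref{sec:step} rules it out. Theorem \ref{th:lower} is proved in Section \ref{sec:lower}. Section \ref{sec:app} contains the applications, and Section \ref{sec:disc} discusses what remains open.

\section{Coarse dimension and partitions}\label{sec:coarse}

\subsection{Preliminaries}

Suppose that Theorem \ref{th:main} fails for some $d,t,u,\eps$, and take a sequence of counterexamples with $C\to\infty$. Place each in a well-ordered set-theoretic structure that contains $\RR$ and all the finite and semi-algebraic objects used below. Take a nonprincipal ultraproduct of these structures; it is $\aleph_1$-saturated. From now on, points, lengths, and finite sets belong to the ultraproduct. Dimensions, complexities, levels, and implied constants are ordinary numbers.

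A \emph{base} is a countable set of elements, and juxtaposition denotes union. Because of the well-ordering, a nonempty set defined over a base has an element defined over that base. A \emph{copy of $a$ over $A$} is an element with the same type as $a$ over $A$.

Let $M=|P||Q|$. For a finite set $S$, let $\delta(S)$ be the standard part of $\log|S|/\log M$. Let $\delta(a/A)$ be the infimum of $\delta(S)$ over all finite sets $S\ni a$ defined over $A$. We use the following standard properties (see \cite{Hru} and \cite[Section 2]{BB}).
\begin{enumerate}[label=(D\arabic*),noitemsep]
\item $\delta(ab/A)=\delta(a/A)+\delta(b/Aa)$. Moreover, $\delta(a/A)$ decreases as $A$ grows and is continuous along increasing sequences of bases.
\item A nonempty finite set $S$ defined over $A$ contains an element $a$ with $\delta(a/A)=\delta(S)$. If $A\subset B$, then every $a$ has a copy $a'$ over $A$ with $\delta(a'/B)=\delta(a/A)$.
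\end{enumerate}
When $B$ contains everything introduced so far, we call $a'$ a \emph{fresh copy}. Put $I(a;b/A)=\delta(a/A)-\delta(a/Ab)$. All the elements we use have finite $\delta$, so $\delta$ and $I$ obey the chain rule and the basic inequalities for entropy and mutual information.

Fix an edge $(p,q)$ with $\delta(pq)=\delta(E(G))$. From here on the letter $E$ denotes a base. The \emph{box over $E$} is the set of pairs $(p',q')$ such that $p'$ is a copy of $p$ and $q'$ is a copy of $q$ over $E$. By compactness, a definable condition that holds on this box holds on a product of sets defined over $E$ that contains it.

The \emph{size} of an extension $Ee$ of $E$ is $\delta(e/E)$, and its \emph{gain} is $I(p;q/E)-I(p;q/Ee)$. We call $e$ a \emph{dual move} if $I(e;p/Eq)=0$. The gain of a dual move is $I(e;p/E)$. It lowers $\delta(p/\cdot)$ by exactly its gain, and $\delta(q/\cdot)$ by at most its size. \emph{Primal moves} are defined symmetrically.

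\subsection{Partitioning}

A semi-algebraic set is \emph{simple} if its complexity is at most a sufficiently large constant depending on $d$ and $t$. We use quantifier elimination and cell decomposition freely \cite{BCR}. An element is \emph{$k$-dimensional over $E$} if it lies in a simple set of dimension at most $k$ defined over $E$. A set $R$ \emph{splits} $C$ if both $C\cap R$ and $C\setminus R$ are nonempty.

We need the $1$-uniform case of the regularity lemma of Tidor and Yu, which they prove by polynomial partitioning.

\begin{theorem}[\cite{TY}]\label{th:TY}
For every $r\ge1$, a finite set $S\subset\RR^k$ has a partition into $O(r^k)$ parts such that the parts split by any one simple set contain at most $|S|/r$ points in total.
\end{theorem}

Let $\gamma>0$ be a small constant.

\begin{lemma}\label{le:part}
Let $y$ be $k$-dimensional over $E$, and let $h>0$ be rational. There is a finite set $C\ni y$, defined over $Ey$, with $\delta(C/E)\le kh$ and with the following property. If $C$ is split by a simple set defined over $Ec$, then $I(C;c/E)\ge(1-\gamma)h$.
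\end{lemma}

\begin{proof}
Take a set $S\ni y$ defined over $E$, contained in the given $k$-dimensional set, with $\delta(S)\le\delta(y/E)+\gamma h$. After a simple injection into $\RR^k$, apply Theorem \ref{th:TY} with $r=M^h$. Let $C$ be the part containing $y$. Then $\delta(C/E)\ge\delta(y/E)-\delta(C)$. For rational $\sigma<\delta(C)$, a simple set splits at most $|S|M^{-h-\sigma}$ parts with at least $M^\sigma$ points. So if $C$ is split, then $\delta(C/Ec)\le\delta(S)-h-\delta(C)$.
\end{proof}

We call $C$ the \emph{part of $y$ at level $h$}, and we ignore the rounding of levels to rationals. Note that $C$ is not split by any simple set defined over an extension of $E$ of size at most $h/2$.

Let $A$ be a base with $\delta(p/A)>0$ and $\delta(q/A)>0$. We claim that there are a defining polynomial $f$ and a number $\eps_0>0$ such that
\begin{equation}\label{eq:undecided}
\text{no extension of $A$ of size at most $\eps_0$ makes the sign of $f$ constant on the box.}
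\end{equation}
Otherwise, a single extension of arbitrarily small size would make all $t$ signs constant. Its box would consist of edges and would have two infinite sides, so it would contain $K_{u,u}$.

Write $f=\sum_{i=0}^{d+1}\varphi_i(p)\psi_i(q)$. By \eqref{eq:undecided}, some $\varphi_i(p)$ is nonzero, and we divide by its absolute value. Then $p$ becomes a point of a simple set $X\subset\RR^{d+1}$ of dimension at most $d$, and $q$ becomes an affine function $f_q$ on $\RR^{d+1}$. In geometric statements, $p$ always means this point. The gradient $\theta$ of $f_q$ is nonzero, again by \eqref{eq:undecided}, and we normalize it to have length $1$. Thus $p$ and $\theta$ are $d$-dimensional, while $f_q$ is $(d+1)$-dimensional.

As long as the total size stays below $\eps_0$, every part of $p$ is split by $\{f_q>0\}$ or by $\{f_q<0\}$. If not, adding that part to the base would make the sign of $f$ constant. The same holds dually. Hence two moves are available at every small level $h$.
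\begin{itemize}[noitemsep]
\item[(P)] Adding the part of $p$ is a primal move of size at most $dh$ and gain at least $(1-\gamma)h$.
\item[(Q)] Adding the part of $f_q$ is a dual move of size at most $(d+1)h$ and gain at least $(1-\gamma)h$.
\end{itemize}
These two moves alone lead to \eqref{eq:old}. The improvement comes from the following result.

\begin{proposition}\label{pr:step}
Let $A$ be a base with $\delta(p/A)>0$ and $\delta(q/A)>0$, and let $\gamma_0>0$. Then $A$ has an extension with gain $g>0$ that lowers each of $\delta(p/\cdot)$ and $\delta(q/\cdot)$ by at most $(1+\gamma_0)\frac{d+1}2g$.
\end{proposition}

We call such an extension \emph{efficient}.

\begin{proof}[Proof of Theorem \ref{th:main} from Proposition \ref{pr:step}]
Write $\alpha_A=\delta(p/A)$ and $\beta_A=\delta(q/A)$, and let
\[
\Psi(\alpha,\beta)=\min\Big\{\beta,\ \frac{\alpha+\beta}{d+1},\ \frac{(d+1)\alpha+(d-1)\beta}{d(d+1)},\ \alpha\Big\}.
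\]
One of the first two terms is the minimum when $\alpha\ge\beta$, and one of the last two when $\alpha\le\beta$. The function $\alpha+\beta-\Psi(\alpha,\beta)$ is increasing, and it is the exponent of $M$ in $Z_d(M^\alpha,M^\beta)$. Since our graphs are counterexamples, there is $\gamma_0\in(0,1)$ such that the empty base satisfies
\begin{equation}\label{eq:bad}
I(p;q/A)\le(1-\gamma_0)\Psi(\alpha_A,\beta_A)-\gamma_0 .
\end{equation}

Build an increasing sequence of bases satisfying \eqref{eq:bad}. At stage $i$, bring $\alpha_A+\beta_A$ within $1/i$ of its infimum over all such extensions. By (D1), the union $A$ satisfies \eqref{eq:bad}, and no extension of $A$ satisfying \eqref{eq:bad} lowers $\alpha_A+\beta_A$. Also $\alpha_A,\beta_A>0$, since $I\ge0$.

Take $\gamma<\gamma_0$. If $\alpha_A>\beta_A$, apply (P) at a level small enough to preserve this inequality. If $\alpha_A<\beta_A$, do the same with (Q). If $\alpha_A=\beta_A$, apply Proposition \ref{pr:step}. In each case the gain $g$ is positive, so $\alpha_A+\beta_A$ drops. In each case $\Psi$ drops by at most $g/(1-\gamma_0)$, so \eqref{eq:bad} is preserved. This is a contradiction.
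\end{proof}

\section{The geometry of a counterexample}\label{sec:geometry}

In this section and the next, we assume that $A$ has no efficient extension. We fix $\gamma$ much smaller than $\gamma_0$, and we fix $f$ as in \eqref{eq:undecided}. Sizes of bases are measured over $A$. Implied constants, and the constants denoted by $L$, may depend on $d,t,\gamma$. Everything we prove about $(p,q)$ also holds for its copies over the base in use.

\subsection{Stability}

\begin{lemma}\label{le:nomove}
There is $\eps_1>0$ with the following property. Let $0<g\le\eps_1$, and let $E\supset A$ have size at most $2\gamma g$. Then over $E$ there is no dual move with gain $g$ and size at most $(1+3\gamma)dg$. There is also no primal move with gain $g$ and size at most $(1+3\gamma)(d-1)g$.
\end{lemma}

\begin{proof}
We omit errors $O_d(\gamma g)$. Follow such a dual move by (P) at level $g$, and let $g'\ge g$ be the gain of (P). The two dimensions drop by at most $(d+1)g$ and $dg+g'$. Both are at most $\frac{d+1}2(g+g')$.

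Follow such a primal move by (Q) at level $h=(d-2)g/d$, with gain $g'\ge h$. The dimensions drop by at most $(d-1)g+g'$ and $g+(d+1)h$. Both are at most $\frac{d^2-2}{2d-2}(g+g')$, which is less than $\frac{d+1}2(g+g')$. In either case we obtain an efficient extension.
\end{proof}

We say that $E$ is \emph{stable at level $h$} if the following holds. Whenever $y$ is defined over $Eq$ and is $d$-dimensional over $E$, and $I(c;q/Ep)=0$, no simple set defined over $Ec$ splits the part of $y$ at level $h$. We define \emph{primally stable} by exchanging $p$ and $q$ and replacing $d$ by $d-1$.

If such a part $C$ is split, then $I(C;p/E)\ge I(C;c/E)\ge(1-\gamma)h$. So by Lemma \ref{le:nomove}, a base of size at most $\kappa$ is stable and primally stable at every level in $[\kappa/\gamma,\eps_1/d]$. When no level is specified below, we use the level $\kappa/\gamma$ for the current bound $\kappa$ on the size.

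We say that $E$ has \emph{thickness} $\tau$ if $\tau$ is defined over $E$ and $|f|\le\tau$ on the box over $E$. The next lemma holds for any Euclidean metric defined over $E$ in which $|\theta|\le1$.

\begin{lemma}\label{le:thick}
Let $E$ be stable at level $h$ and have size at most $\eps_0-2dh$. Let $\tau\ge0$, and suppose that one of the following holds, where $\tau,H,y_0,V,w,\Sigma$ and the ball are defined over $E$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item $p$ is within distance $\tau$ of a hyperplane $H$.
\item $|f_q(y_0)|\le\tau$.
\item $p$ lies in a ball of radius $R$, $|\theta\cdot V|\le w$ for a unit vector $V$, and $\tau=wR$.
\item $p$ is within distance $\tau$ of a simple set $\Sigma$ of dimension less than $d$, and $E$ is primally stable at level $h$.
\end{enumerate}
Then there is $e$ with $\delta(e/E)\le2dh$ such that $Ee$ has thickness $2\tau$. In cases (a)--(c), $e$ is defined over $Eq$.
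\end{lemma}

\begin{proof}
In cases (a)--(c), we approximate $f_q$ by an affine function $\tilde f_q$. In (a), compose $f_q$ with the projection onto $H$. In (b), take $f_q-f_q(y_0)$. In (c), compose $f_q$ with the projection onto the hyperplane orthogonal to $V$ through the center of the ball. Then $|f-\tilde f|\le\tau$ on the box. Moreover, the halfspace $\{\tilde f_q>\tau\}$ belongs to a $d$-dimensional family defined over $E$. Let $C^+$ be its part at level $h$.

By stability with $c=p$, either every halfspace in $C^+$ contains $p$ or none does. In the first case $f>0$ on the box over $EC^+$, contrary to \eqref{eq:undecided}. Hence $f\le2\tau$ on that box. Treating $\{\tilde f_q<-\tau\}$ in the same way gives a part $C^-$, and we take $e=(C^+,C^-)$.

In case (d), let $\tilde p$ be a nearest point to $p$ in the closure of $\Sigma$, and let $e$ be the part of $\tilde p$. It is split by neither $\{f_q>\tau\}$ nor $\{f_q<-\tau\}$, and the same argument applies.
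\end{proof}

\subsection{Choosing coordinates}

We say that a property is reached from $E$ at \emph{bounded cost} if, whenever $E$ has size at most $\kappa$ for a sufficiently small $\kappa>0$, some extension of $E$ of size at most $L\kappa$ has the property. We say that $E$ has \emph{radius} $R$ if $p$ lies in a ball of radius $R$ defined over $E$. A radius can be divided by any constant at no cost, by subdividing the ball. By \eqref{eq:undecided}, a small base never has radius $0$ or thickness $0$.

\begin{lemma}\label{le:coord}
There is a base $A_1$ of arbitrarily small size with the following properties, after a linear change of coordinates and a rescaling of $f$, both defined over $A_1$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item $|\theta|\le1$, and $p$ lies in a unit ball $B_0$ defined over $A_1$. We may replace $X$ by the graph of a function over the projection of $10B_0$ to a coordinate hyperplane, with bounded first and second derivatives.
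\item If $E\supset A_1$ has thickness $\tau$, then radius $\tau$ is reached at bounded cost.
\item If $E\supset A_1$ has radius $R\le1$, then radius $R^2$ is reached at bounded cost.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{The metric.} Take $d+2$ independent copies of $q$ over $Ap$. Their gradients are linearly dependent, so one of them is a combination of the others with coefficients in $[-1,1]$. We may assume that this one is $q$, and we call the others $q_1,\ldots,q_{d+1}$. Let $C$ be the part of $\theta$ over $A$ at a small level. By stability,
\[
C\subset[-1,1]\theta_1+\cdots+[-1,1]\theta_{d+1}.
\]
The seminorm $v\mapsto\max_{\theta'\in C}|\theta'\cdot v|$ is a norm, since otherwise Lemma \ref{le:thick}(c) would give thickness $0$. Add $C$ to the base. By John's theorem, we can choose coordinates in which
\begin{equation}\label{eq:frame}
|\theta|\le1\qquad\text{and}\qquad|v|=O\big(\max_i|\theta_i\cdot v|\big)\quad\text{for all }v.
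\end{equation}

\textbf{Proof of (ii).} Suppose that $E$ has thickness $\tau$. Then $|f_{q^*}(p)|\le\tau$ for some $q^*\in Q$ defined over $E$. So in the \emph{original} metric, $p$ is within $\tau$ of a hyperplane defined over $E$. Apply Lemma \ref{le:thick}(a), in that metric, to each of the edges $(p,q_i)$. Over the resulting base, let $C_i$ be the part of $\theta_i$. We can now define $q_i^*\in Q$, with gradient in $C_i$, such that $|f_{q_i^*}(p)|\le2\tau$.

Let $\Omega$ be the part of $p$ over $E$ at twice the size of all these data. The slabs $\{|f_{q_i^*}|\le2\tau\}$ do not split $\Omega$, so they contain it. Let $v$ be a longest difference of two points of $\Omega$. The set $\{\theta':|\theta'\cdot v|\le4\tau\}$ is defined over $Ep$ and meets $C_i$. By stability it contains $\theta_i$. Now \eqref{eq:frame} gives $\diam\Omega=O(\tau)$.

\textbf{Proof of (i).} We use a standard decomposition (compare \cite{KP}). Outside a set of dimension less than $d$, the set $X$ is a union of $O(1)$ graphs of $C^3$ functions $\phi$ with bounded gradient. Each $\phi$ is defined on a proper open subset $U$ of a coordinate hyperplane, and its second and third partial derivatives have constant sign there. Then $|\partial_i\partial_j\phi|$ is monotone in the $i$th variable. Integrating in the direction in which it increases gives
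\[
|\partial_i\partial_j\phi(x)|=O\big(1/\operatorname{dist}(x,\partial U)\big).
\]
Let $r(p)$ be this distance for the graph containing $p$, and put $r(p)=0$ if there is no such graph. Then $p$ is within $O(r(p))$ of a fixed simple set $\Sigma$ of dimension less than $d$.

Take two independent copies of $p$ over $q$ and the current base. We may assume that they are $p$ and $p_1$, with $r(p_1)\le r(p)$. By primal stability, the least element $\ell$ of the part of $r(p)$ satisfies $r(p_1)\le\ell\le r(p)$. Add $\ell$ to the base. Lemma \ref{le:thick}(d) gives thickness $O(\ell)$ for the edge $(p_1,q)$. This yields a point $y_0$, defined over the new base, with $|f_q(y_0)|=O(\ell)$. Lemma \ref{le:thick}(b) now gives thickness $O(\ell)$ for $(p,q)$, and (ii) gives radius $\ell/100$. In particular $\ell>0$. Multiply all lengths and all values of $f$ by $100/\ell$. This proves (i) and preserves (ii).

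\textbf{Proof of (iii).} Take a point of $X$ in the given ball, defined over $E$. By (i), $p$ is within $O(R^2)$ of the tangent hyperplane at this point. Apply Lemma \ref{le:thick}(a), and then (ii).
\end{proof}

The next lemma says that the hyperplanes adjacent to $p$ are transversal to any prescribed direction. Let $c_0>0$ be a sufficiently small constant.

\begin{lemma}\label{le:trans}
Given $K$ and $\eps>0$, we can choose $A_1$ as above, a base $A_2\supset A_1$ defined over $A_1p$, a number $\eta\in(0,c_0]$ defined over $A_2$, and a finite set $C_0\ni\theta$ defined over $A_1q$, with the following properties.
\begin{enumerate}[label=(\roman*),noitemsep]
\item $A_2C_0$ has size at most $\eps$, and $A_2$ has radius $\eta^{2K}/8$.
\item If $V$ is a unit vector with $I(V;q/A_2p)=0$, then $|\theta'\cdot V|\ge\eta$ for every $\theta'\in C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_0$ be the part of $\theta$ over $A_1$. Define its \emph{width} to be
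\[
w_0=\min_{|V|=1}\max_{\theta'\in C_0}|\theta'\cdot V|.
\]
By Lemmas \ref{le:thick}(c) and \ref{le:coord}(ii), radius $w_0/2$ is reached at bounded cost. Let $\Omega$ be the part of $p$ over $A_1$ at twice the size used so far. That ball does not split $\Omega$, so $0<\diam\Omega\le w_0$. Put $\eta=\min\{c_0,\diam\Omega\}$.

Repeated use of Lemma \ref{le:coord}(iii) gives radius $\eta^{2K}/16$. As before, a part $\Omega'$ of $p$ over $A_1$ at a higher level lies in this ball. Take $A_2=A_1\Omega\Omega'$. If $A_1$ is small enough in terms of $K$ and $\eps$, then (i) holds.

For (ii), the set $\{\theta':|\theta'\cdot V|<\eta\}$ does not contain $C_0$, because $\eta\le w_0$. It does not split $C_0$, by the stability of $A_1$. So it is disjoint from $C_0$.
\end{proof}

\section{Proof of Proposition \ref{pr:step}}\label{sec:step}

We need one more elementary fact.

\begin{lemma}\label{le:cover}
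Let $Z$ be a simple $C^1$ manifold of dimension $k$, and let $\Phi$ be an affine map to $\RR^k$. Let $S$ be the set of $y\in Z$ such that $|\Phi(y)|\le\lambda$ and $|d\Phi(v)|\ge\sigma|v|$ for all $v\in T_yZ$, where $\sigma>0$. Then $S$ is a union of $O(1)$ sets of diameter $O(\lambda/\sigma)$.
\end{lemma}

\begin{proof}
The fibers of $\Phi$ on $S$ are finite. So $S$ is a union of $O(1)$ pieces that $\Phi$ maps homeomorphically onto cells. Two points of a cell are joined within it by a path of bounded complexity. Each coordinate is monotone on $O(1)$ arcs covering this path, so its length is $O(\lambda)$. Its lift to $S$ has length $O(\lambda/\sigma)$.
\end{proof}

We now construct an efficient extension of $A$, which contradicts our assumption. Fix a small $s>0$, and then $\eps>0$ much smaller than $s$. Put
\[
b=d+4,\qquad K=b(\lceil1/\eps\rceil+1),
\]
and apply Lemma \ref{le:trans}. All the bases to which we apply \eqref{eq:undecided} will have size $O(s)$.

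Let $h_2=\eps/(d+1)$ and $h_1=\gamma h_2/d$. A \emph{good move} over $E$ is an element $e$ defined over $Eq$, of size at most $\eps$, whose gain is at least
\[
\max\{h_1/2,\ (1-2\gamma)\,\delta(e/E)/d\}.
\]
Suppose that $E$ has no good move. Then Lemma \ref{le:part} shows that $E$ is stable at level $h_1$. It also shows that $Ee$ is stable at level $h_2$ for every $e$ defined over $Eq$ with $\delta(e/E)\le dh_1$.

\medskip\noindent\textbf{A thin box.}
Take two independent copies of $p$ over $A_2q$, with their parts over $A_2$ at level $s$. We may assume that they are $p$ and $p^*$, with parts $\Omega$ and $\Omega^*$, and that
\[
\tau:=\diam\Omega^*\le\diam\Omega .
\]
By Lemma \ref{le:trans}(i), $0<\tau\le\eta^{2K}/4$. Since the sign of $f_q$ is not constant on $\Omega^*$, we have $|f_q|\le\tau$ on $\Omega^*$.

Start with the dual move $\Omega^*$ and apply good moves for as long as possible. Their total gain cannot reach $ds/\gamma$, since at that moment the combined move would violate Lemma \ref{le:nomove}. So the process ends with a dual move $D$ over $A_2$, of size $O(s)$, such that $A_2D$ has no good move.

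Let $C$ be the part of $\theta$ over $A_2D$ at level $h_1$, and let $w_1\le1$ be its width. Put
\[
w=\min\{w_1,\ \tau\eta^{-K}\}.
\]
Apply case (b) or (c) of Lemma \ref{le:thick} over $A_2DC$, according to which term is smaller, and then add $C_0$. We obtain a dual move $D'$ that includes $D$, $C$, and $C_0$, such that
\begin{equation}\label{eq:thin}
A_2D'\text{ has thickness }2w\eta^K,\qquad\delta(D'/A_2D)=O(\eps).
\end{equation}
In particular $w>0$.

\medskip\noindent\textbf{Choosing the scale.}
Take $P_0\subset P$, defined over $A_2$ and containing $p$, with $\delta(P_0)\le\delta(p/A_2)+\eps$. Let $\mu(p,R)$ be the fraction of $P_0$ within distance $R$ of $p$. Let $a_j\in[0,1]$ be the standard part of $-\log_M\mu(p,w\eta^j)$. The sequence $a_j$ is nondecreasing, so there is $j$ with $0\le j\le K-b$ and $a_{j+b}-a_j\le\eps$.

Let $R^-(p)$ be the least $R$ with $\mu(p,R)\ge M^{-a_{j+b}-\eps}$. It is a function of $p$, and $R^-(p)\le w\eta^{j+b}$. Let $\rho$ be the largest element of its part over $A_2$. Since $D'$ is a dual move, primal stability gives
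\[
R^-(p)\le\rho\le w\eta^{j+b}.
\]
Let $W$ be the cube containing $p$ in the grid of cubes of diameter $\rho$ (a single point if $\rho=0$). Only $O(M^{a_{j+b}+\eps})$ cubes contain a point $y$ with $R^-(y)\le\rho$. Hence $\delta(W/A_2\rho)\le a_{j+b}+\eps$.

We also have $\delta(W/A_2\rho)\ge s/L$. Indeed, by Lemma \ref{le:coord}(iii), radius $\rho^2$ is reached from $A_2\rho W$ at bounded cost. Since $\rho^2\le\tau^2\eta^{-2K}\le\tau/4$, the resulting ball splits $\Omega$. So the resulting base has size at least $s/2$.

In particular $a_j>\eps$. Let $R^+(p)$ be the least $R$ with $\mu(p,R)\ge M^{-a_j+\eps}$, and let $\rho'$ be the least element of its part over $A_2$. As before, $w\eta^j\le\rho'\le R^+(p)$. Put $A_3=A_2\rho\rho'$. This base has size $O(\eps)$ and is defined over $A_2p$. Thus $A_3$ and $W$ are common to all copies of $(q,D')$ over $A_2p$.

Let $W'$ be the grid cube of diameter $\rho'/2$ containing $p$. It contains at most an $M^{-a_j+\eps}$ fraction of $P_0$, so $\delta(W'/A_3)\ge a_j-O(\eps)$. Also, $W$ leaves only $O(1)$ choices for $W'$. Writing $a=\delta(W/A_3)$, we conclude that
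\begin{equation}\label{eq:scale}
a\ge s/L,\qquad\delta(W/A_3W')=O(\eps),\qquad\rho\le w\eta^b,\qquad\max\{\rho,w\eta^K\}\le\eta^b\rho'.
\end{equation}
Put
\[
g_1=I(W;D'/A_3),\qquad g_W=I(W;q/A_3),\qquad x=\delta(W/A_3q)=a-g_W .
\]
Since $D'$ is a dual move, $g_1\le g_W$.

\medskip\noindent\textbf{Locating the cube.}
We show that each remaining degree of freedom of $p$ can be removed at cost $g_1$.

\medskip\noindent\emph{Claim.} Let $z$ be an element, and let $Z$ be a simple $C^1$ manifold of dimension $k\le d$ defined over $A_3z$. If $p$ is within $O(\rho/\eta)$ of $Z$, then $\delta(W/A_3z)\le kg_1+O(\eps)$.

\medskip
To prove the claim, fix $y\in Z$ with $|y-p|=O(\rho/\eta)$. We choose affine functions $F_1,\ldots,F_k$ in turn. At stage $i$, take a unit vector $V_i\in T_yZ$ orthogonal to $\nabla F_1,\ldots,\nabla F_{i-1}$. Take a fresh copy $(\tilde q,\tilde D')$ of $(q,D')$ over $A_2p$, and let $\tilde C_0$ be its set $C_0$. By Lemma \ref{le:trans}(ii), $|\theta'\cdot V_i|\ge\eta$ for all $\theta'\in\tilde C_0$.

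By \eqref{eq:thin}, $\tilde D'$ defines an affine function whose gradient lies in $\tilde C_0$ and has length at most $1$, and whose absolute value at some point of $W$ is at most $2\eta^b\rho'$. Let $D_i$ be a fresh copy of $\tilde D'$ over $A_3W\tilde C_0$, and let $F_i$ be the corresponding function. It has the same properties. Therefore
\[
|\nabla F_i\cdot V_i|\ge\eta,\qquad|F_i(y)|=O(\eta^{b-1}\rho').
\]
Moreover, $D_i$ depends on the earlier elements only through $W$ and $\tilde C_0$. So
\[
I(W;D_i/A_3zD_1\cdots D_{i-1})\le I(W\tilde C_0;D_i/A_3)\le g_1+O(\eps).
\]

On $T_yZ$, the least singular value of $(F_1,\ldots,F_k)$ is at least a constant times $\eta^k$. By Lemma \ref{le:cover}, the elements $z,D_1,\ldots,D_k$ confine $y$ to $O(1)$ sets of diameter $O(\eta^{b-1-k}\rho')=O(\rho')$. They therefore leave $O(1)$ choices for $W'$. By \eqref{eq:scale}, $\delta(W/A_3zD_1\cdots D_k)=O(\eps)$. The chain rule proves the claim.

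\medskip
Taking $Z=X$ gives $a\le dg_1+O(\eps)$. Thus $a=O(s)$, and
\begin{equation}\label{eq:first}
g_W\ge s/L,\qquad x\le(d-1)g_1+O(\eps).
\end{equation}

\medskip\noindent\textbf{The flat step.}
Over $A_3W$, apply good moves until their total gain reaches $g_W$ or no good move is left. Call the combined move $B$ and its gain $g_B$. Its size is at most $dg_B/(1-2\gamma)$. Put
\[
g=g_W+g_B,\qquad\Lambda=\max\{g_W-g_B,\,0\}.
\]
We will prove that
\begin{equation}\label{eq:key}
x\le\frac{d-1}2\,g+\frac{\max\{d-3,0\}}2\,\Lambda+O(\eps).
\end{equation}
If $g_B\ge g_W$, this follows from \eqref{eq:first}. So assume that $g_B<g_W$ and no good move is left.

The point $p$ is within $O(\rho^2)$ of a tangent hyperplane of $X$ defined over $A_3W$. By Lemma \ref{le:thick}(a), we can enlarge $B$ by size $O(\eps)$ to an element $B'$, defined over $A_3Wq$, such that $A_3WB'$ has thickness $O(\rho^2)$. Let $p'$ be a fresh copy of $p$ over $A_3WB'$. Then $p'\in W\cap X$, and
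\begin{equation}\label{eq:near}
f_q(p)=O(\rho^2),\qquad f_q(p')=O(\rho^2).
\end{equation}
Put $g_2=I(Wp';q/A_3D')$. Since $p'$ depends on $(q,D')$ only through $W$ and $B'$,
\begin{equation}\label{eq:sum}
g_1+g_2\le I(Wp';qD'/A_3)\le g_W+I(p';B'/A_3W)\le g+O(\eps).
\end{equation}

\medskip\noindent\textbf{Two hyperplanes from the thin box.}
We now remove one degree of freedom of $p$ at cost $g_2$. Let $T=T_pX$. By Lemma \ref{le:trans}(ii), every element of $C_0$ has a projection to $T$ of length at least $\eta$. For two vectors with nonzero projections to $T$, let $\angle(\cdot,\cdot)$ be the sine of the angle between these projections. This is a metric on the lines of $T$.

Take a large constant number of independent copies of $q$ over $A_2Dp$. Consider a closest pair of their gradients in this metric. By a packing argument, some third gradient is at least four times as far from the second member of the pair. So we may assume that there are independent copies $q,q^*,q^\circ$ with
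\[
\angle(\theta,\theta^*)\le\Delta/4,\qquad\text{where }\Delta=\angle(\theta^*,\theta^\circ).
\]
By the stability of $A_2D$, every $\theta'\in C$ satisfies $\angle(\theta',\theta^*)\le\Delta/4$. Testing $C$ against a unit vector of $T$ orthogonal to $\theta^*$ shows that $w\le w_1\le\Delta$. By \eqref{eq:scale},
\begin{equation}\label{eq:angle}
\rho\le\Delta\eta^4 .
\end{equation}

Let $q''$ be a fresh copy of $q$ over $A_3WD'p'$. Its gradient $\theta''$ lies in $C\cap C_0$, so
\[
\angle(\theta'',\theta)\le\Delta/2,\qquad\angle(\theta'',\theta^\circ)\ge3\Delta/4,\qquad f_{q''}(p')=O(\rho^2).
\]
The vector $p-p'$ has length at most $\rho$ and is within $O(\rho^2)$ of $T$. By \eqref{eq:near}, it is within $O(\rho^2/\eta)$ of $T\cap\theta^\perp$. It follows that
\[
f_{q''}(p)=f_{q''}(p')+\theta''\cdot(p-p')=O(\Delta\rho+\rho^2/\eta)=O(\Delta\rho).
\]
Also $f_{q^\circ}(p)=O(\rho^2)$, since $q^\circ$ is a copy of $q$ over $A_2p$.

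These estimates give a common zero of $f_{q^\circ}$ and $f_{q''}$ on $X$ near $p$. To see this, choose orthonormal $V,V'\in T$ with
\[
\theta^\circ\cdot V=0,\qquad|\theta''\cdot V|\ge3\eta\Delta/4,\qquad|\theta^\circ\cdot V'|\ge\eta .
\]
At the point of $X$ that lies over $p+\xi V+\xi'V'$, the two equations take the form
\[
\xi'=O\Big(\frac{\rho^2+\xi^2+\xi'^2}\eta\Big),\qquad
\xi=O\Big(\frac{\Delta\rho+|\xi'|+\xi^2}{\eta\Delta}\Big).
\]
Let $L_0$ be a large constant. By \eqref{eq:angle} and $\eta\le c_0$, the right-hand sides map the rectangle $|\xi|\le L_0\rho/\eta$, $|\xi'|\le L_0^3\rho^2/\eta^3$ into itself. Brouwer's theorem gives a common zero $y\in X$ with $|y-p|=O(\rho/\eta)$.

From $p$ to $y$, the tangent space of $X$ turns by $O(\rho/\eta)=O(\Delta\eta^3)$. The determinant of $(\theta^\circ,\theta'')$ on $(V,V')$ has absolute value at least $3\Delta\eta^2/4$. So the two gradients are still independent on $T_yX$. Let $Z$ be the set of all common zeros on $X$ at which they are independent. It is a simple manifold of dimension $d-2$, and it contains $y$. The claim gives
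\[
\delta(W/A_3Dq^\circ q'')\le(d-2)g_1+O(\eps).
\]

On the other hand, $\delta(W/A_3Dq^\circ)=\delta(W/A_3Dq)=x$. By the choice of $q''$ and by \eqref{eq:thin},
\[
I(W;q''/A_3Dq^\circ)\le\delta(q/A_3D)-\delta(q/A_3WD'p')\le g_2+O(\eps).
\]
Therefore
\begin{equation}\label{eq:second}
x\le(d-2)g_1+g_2+O(\eps).
\end{equation}

If $d=2$, adding \eqref{eq:first} to \eqref{eq:second} and using \eqref{eq:sum} gives $2x\le g+O(\eps)$. If $d\ge3$, then \eqref{eq:second} and \eqref{eq:sum} give $x\le(d-3)g_W+g+O(\eps)$. Since $2g_W=g+\Lambda$, both statements are \eqref{eq:key}.

\medskip\noindent\textbf{Summing up.}
Extend $A$ to $A_3WB$, and then apply (Q) at level $h=\frac{d-1}{d+1}\Lambda$. (If $h=0$, do nothing.) Let $g'\ge(1-\gamma)h$ be the gain of this last move. The element $D$ is not part of the extension; it was needed only to prove \eqref{eq:key}.

Up to errors $O_d(\gamma g)+O(\eps)$, the total gain is $g+g'$. By \eqref{eq:key} and the inequality $(d-3)(d+1)\le(d-1)^2$, the dimension of $p$ drops by at most
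\[
a+g_B+g'=x+g+g'\le\frac{d+1}2\,g+\frac{d-1}2\,h+g'\le\frac{d+1}2(g+g').
\]
The dimension of $q$ drops by at most
\[
g_W+dg_B+(d+1)h=\frac{d+1}2\,g-\frac{d-1}2\,\Lambda+(d+1)h=\frac{d+1}2(g+h).
\]
By \eqref{eq:first}, $g\ge s/L$, which is much larger than $\eps$. So the extension is efficient. This proves Proposition \ref{pr:step}, and with it Theorem \ref{th:main}.\qed

\section{Proof of Theorem \ref{th:lower}}\label{sec:lower}

We return to ordinary real numbers. The terms $m$ and $n$ are attained by stars, and we may assume that $mn$ is large. We treat the other two terms together.

In the \emph{flat case}, let $k=d$ and let $\mu$ be the uniform measure on $[-1,1]^d$. In the \emph{curved case}, let $k=d+1$ and let $\mu$ be the uniform measure on the unit sphere of $\RR^{d+1}$. For $y=(y',y_k)\in\RR^k$ and $q=(\xi,c)\in[0,\frac1{10k}]^k$, put
\[
F(y,q)=y_k-\xi\cdot y'-c .
\]
Choose $m$ independent points with law $\mu$ and $n$ independent uniform parameters $q$. Join $y$ and $q$ when $|F(y,q)|\le\lambda$, where the small number $\lambda\ge(mn)^{-O(1)}$ is set below. The expected number of edges is $\Omega(\lambda mn)$. In the curved case, stereographic projection turns each slab into a region of $\RR^d$ bounded by two spheres or hyperplanes.

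By John's theorem and rounding, there is a family of $\lambda^{-O(1)}$ rectangular boxes in $\RR^k$ with the following property. Every convex subset of $[-2,2]^k$ that contains a ball of radius $\lambda$ lies in a box of the family, and that box lies in a constant dilate of the set. Let $\zeta=(mn)^{-\eps}$. A box of $\mu$-measure at most $\zeta/m$ contains $u$ of the points with probability at most $\zeta^u$. The same holds for the parameters, with $\zeta/n$ in place of $\zeta/m$. If $u$ is large, then with probability at least $1-\lambda^2$ no box of the family has either defect. We fix such an outcome with $\Omega(\lambda mn)$ edges.

Suppose that it contains $K_{u,u}$. Apply the property above to the $\lambda$-neighborhoods of the convex hulls of the two sides. We obtain boxes $R$ and $R'$ with
\[
\mu(R)\ge\zeta/m,\qquad\vol R'=\Omega(\zeta/n).
\]
Since $F$ is affine in each argument, $F=O(\lambda)$ on $R\times R'$. Now $F(y,q)$ is the scalar product of $(1,y',y_k)$ and $(-c,-\xi,1)$. Choose a largest simplex in each box, and take the determinant of the matrix of values of $F$ at their vertices. This gives
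\begin{equation}\label{eq:vol}
\vol R\cdot\vol R'=O(\lambda^{k+1}).
\end{equation}

In the flat case $\vol R=\Omega(\zeta/m)$. So \eqref{eq:vol} forces $\lambda\ge(mn)^{-\frac1{d+1}-O(\eps)}$.

In the curved case we use the affine isoperimetric inequality (see \cite{Schneider}). Applied to the intersection of a convex body with a ball, it says the following. A convex body of volume $v$ in $\RR^d$ meets a sphere of radius between $1/2$ and $1$ in a set of area $O(v^{(d-1)/(d+1)})$.

The box $R$ lies within $O(\lambda)$ of a hyperplane that passes near the origin. Its projection to that hyperplane has volume $O(\vol R/\lambda)$. Slicing by parallel hyperplanes, we get
\[
\zeta/m\le\mu(R)=O\Big(\lambda\,(\vol R/\lambda)^{\frac{d-1}{d+1}}\Big).
\]
Together with \eqref{eq:vol}, this forces $\lambda\ge m^{-\frac1d}n^{-\frac{d-1}{d(d+1)}}(mn)^{-O(\eps)}$.

In each case, take $\lambda$ just below the stated bound. The graph is then $K_{u,u}$-free and has $\Omega(\lambda mn)$ edges. After rescaling $\eps$, this gives the first two terms of $Z_d(m,n)$.\qed

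\section{Applications}\label{sec:app}

\subsection{Incidences with spheres}

The polynomial $|p-o|^2-R^2$ is a combination of the $d+2$ functions $1,p_1,\ldots,p_d,|p|^2$. Theorem \ref{th:main} therefore gives the following.

\begin{corollary}\label{co:spheres}
Consider $m$ points and $n$ spheres of arbitrary radii in $\RR^d$. If their incidence graph is $K_{u,u}$-free, then they have $O((mn)^\eps Z_d(m,n))$ incidences.
\end{corollary}

The hypothesis holds whenever no $(d-2)$-dimensional sphere contains $u\ge2$ of the points. In the plane it always holds with $u=3$. So any $m$ points and $n$ circles have
\[
O\big((mn)^\eps(m^{2/3}n^{2/3}+m^{1/2}n^{5/6}+m+n)\big)
\]
incidences. In $\RR^3$, the two main terms are $(mn)^{3/4}$ and $m^{2/3}n^{5/6}$.

\subsection{Points on a hypersurface}

The proof of Theorem \ref{th:main} used only that each predicate is an affine function on a $d$-dimensional semi-algebraic subset of $\RR^{d+1}$. It therefore also proves the following.

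\begin{corollary}
Let $P$ be a set of $m$ points on a constant-degree hypersurface in $\RR^{d+1}$, where $d\ge2$. Let $Q$ be a set of $n$ hyperplanes, simplices, or other Boolean combinations of a fixed number of halfspaces. If the incidence graph is $K_{u,u}$-free, then it has $O((mn)^\eps Z_d(m,n))$ edges.
\end{corollary}

\section{Discussion}\label{sec:disc}

We have not determined the exponents for all semi-algebraic graphs in $(\RR^{d_1},\RR^{d_2})$. Our proof relies on the fact that the gradient $\theta$ ranges over a $d$-dimensional set, which lets us apply stability to it. This fails when the rank exceeds $d+2$. It is natural to conjecture that for $m=n$ the exponent is always $2d/(d+1)$, where $d=\min\{d_1,d_2\}$.

The regions in Theorem \ref{th:lower} have positive thickness, so Corollary \ref{co:spheres} need not be tight for exact incidences. Finally, the compactness argument gives no explicit value for the constant in Theorem \ref{th:main}, and we do not know whether the factor $(mn)^\eps$ can be removed.

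\end{document}
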